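\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\title{Growth Tight Actions Without Contracting Elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{reftheorem}{Theorem}
\newtheorem*{refcorollary}{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{remark}
\newtheorem{claim}{Claim}[theorem]

\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\fam}{\mathcal{H}}
\newcommand{\places}{\mathcal{V}}
\newcommand{\bp}{o}
\newcommand{\rate}{\delta}
\newcommand{\act}{\curvearrowright}
\newcommand{\kk}{\Bbbk}
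\newcommand{\bS}{\mathbf{S}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\clball}[2]{\overline{\mathcal{B}}_{#1}(#2)}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator{\Comp}{Comp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\EL}{EL}

\begin{document}

\begin{abstract}
Arzhantseva, Cashen, and Tao proved that an action with a strongly contracting element is growth tight if it is quasi-convex or has small complementary growth exponent. We replace the contracting element by a property of the abstract group. This property holds for acylindrically hyperbolic groups, which gives a common generalization of their theorem and of the recent theorem of Ding and Yang on word metrics. It also holds for every finitely generated Zariski dense subgroup of an almost simple algebraic group, over any field. For instance, $\SL_3(\mathbb{Z}[t])$, which is not acylindrically hyperbolic and has many infinite quotients, is growth tight for every word metric. In both cases the growth gap is uniform over subgroups with a common confining set. For linear groups with no infinite solvable normal subgroup, and for products of acylindrically hyperbolic groups, we give a necessary and sufficient condition: such an action fails to be growth tight exactly when there are two infinite normal subgroups with finite intersection, one of which has the full growth exponent.
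\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Suppose that a finitely generated group $G$ acts isometrically and properly discontinuously on a proper geodesic metric space $\X$. We then call $\X$ a \emph{$G$--space}. Fix $\bp\in\X$ and put $|g|:=d(\bp,g.\bp)$. A subset $A\subset G$ and the coset space of a subgroup $H\leqslant G$ have \emph{growth exponents}
\begin{align*}
\rate_A&:=\limsup_{r\to\infty}\frac1r\log\#\{g\in A: |g|\leqslant r\},\\
\rate_{H\backslash G}&:=\limsup_{r\to\infty}\frac1r\log\#\{Hg: |g|\leqslant r\}.
\end{align*}
For a normal subgroup $N$ we write $\rate_{G/N}$ in place of $\rate_{N\backslash G}$.

\begin{definition}[\cite{ACT}]
The action $G\act\X$ is \emph{growth tight} if no infinite normal subgroup $N$ has $\rate_{G/N}=\rate_G$.
\end{definition}

The notion goes back to Grigorchuk and de la Harpe \cite{GH}, who considered word metrics. They observed that a non-abelian free group with a free basis is growth tight, while $F_2\times F_2$ with the union of two free bases is not. Positive results followed for hyperbolic groups \cite{AL}, free products \cite{Sam}, Kleinian groups \cite{DPPS}, and relatively hyperbolic groups \cite{Yan14}.

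The main theorem of Arzhantseva, Cashen, and Tao \cite[Theorems~6.3 and~6.4]{ACT} proves growth tightness for a non-elementary group under two hypotheses. The first is that some element is strongly contracting for $G\act\X$. The second is that $\X$ is quasi-convex, or else that the complementary growth exponent is smaller than $\rate_G$. We call an action \emph{tame} if it satisfies the second hypothesis; see Definition~\ref{def:tame}. Cocompact actions, including those on Cayley graphs, are tame. So are the statistically convex-cocompact actions of Yang \cite{Yan19}.

The theorem has since been extended in several directions. Cashen and Tao \cite{CT} treated $L^p$ products of cocompact actions with strongly contracting elements. Ding and Yang \cite{DY24}, keeping the strongly contracting element, replaced normal subgroups by confined subgroups. Ding, Mart\'inez-Granado, and Zalloum \cite{DMZ} found growth tight word metrics on mapping class groups. Most recently, Ding and Yang \cite{DY26} proved that every word metric on an acylindrically hyperbolic group is growth tight, again with a version for confined subgroups. They note that their argument also applies to the marking graph and to the spine of Outer Space.

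Each of these results concerns an acylindrically hyperbolic group or a product of such groups. We show that negative curvature can be dispensed with, both in the space and in the group.

\begin{reftheorem}[Theorem~\ref{thm:main}]
Let $G$ be a finitely generated group that is either
\begin{enumerate}
\item acylindrically hyperbolic, or
\item Zariski dense in a connected almost simple algebraic group over an algebraically closed field of any characteristic.
\end{enumerate}
Then every tame action of $G$ on a $G$--space is growth tight.
\end{reftheorem}

A non-elementary group with a strongly contracting element is acylindrically hyperbolic, by \cite[Section~1.4]{ACT} and \cite[Theorem~1.2]{Osi}. Thus case (1) contains both the theorem of \cite{ACT} and the growth tightness theorem of \cite{DY26}. It adds the non-cocompact tame actions that have no strongly contracting element. In both cases we get more: the gap is uniform over all subgroups confined by a given finite set. This includes the corresponding statements of \cite{DY24,DY26}.

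Case (2) requires no discreteness, and the $G$--space need not be related to the linear representation. It produces growth tight groups of higher rank that, unlike irreducible lattices, have many infinite proper quotients.

\begin{refcorollary}[Corollary~\ref{cor:elementary}]
For $n\geqslant3$ the group $\SL_n(\mathbb{Z}[t])$ is growth tight with respect to every finite generating set. It has infinite normal subgroups of infinite index, and it is not acylindrically hyperbolic.
\end{refcorollary}

Linear groups such as $F_2\times F_2$ can fail to be growth tight, for a simple reason. If normal subgroups $N$ and $N'$ have finite intersection, then $N'$ survives in $G/N$, so $\rate_{G/N}\geqslant\rate_{N'}$. Our second main theorem says that, in a large class of groups, nothing else can go wrong.

\begin{reftheorem}[Theorem~\ref{thm:characterization}]
Let $G$ be a finite direct product of finitely generated groups, each of which is acylindrically hyperbolic or is linear with no infinite solvable normal subgroup. To every normal subgroup $N$ of $G$ there corresponds a normal subgroup $N^\perp$, with $N\cap N^\perp$ finite, such that for every tame action of $G$:
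\[\rate_{G/N}=\rate_G\quad\Longleftrightarrow\quad\rate_{N^\perp}=\rate_G.\]
A tame action of $G$ fails to be growth tight if and only if $G$ has two infinite normal subgroups with finite intersection, one of which has growth exponent $\rate_G$.
\end{reftheorem}

For example, an arbitrary word metric on $F_2\times F_2$ is growth tight precisely when both factors, with the restricted metric, have smaller growth exponent than the product. In contrast to \cite{CT}, the metric does not have to split.

\subsection{Limits of the Results}
Tameness cannot be omitted. The examples of Dal'bo, Otal, and Peign\'e \cite{DOP} yield actions of relatively hyperbolic groups on hyperbolic spaces that are not growth tight; see \cite[Section~8.3]{ACT}. The gap is not uniform over all infinite normal subgroups, even for hyperbolic groups; see \cite[Section~0.1]{ACT}. Our method gives no information about quotients by amenable normal subgroups, and we return to this point in Question~\ref{q:radical}.

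\subsection{Outline of the Proof of the Main Theorems}
We show that a coset $Hg$ usually contains exponentially many elements that are not much longer than $g$. They are obtained by inserting short elements at points along a geodesic from $\bp$ to $g.\bp$. This strategy is due to Ding and Yang, following an argument of Ding and Liu for free groups \cite{DY24}. The difficulty is to see that different insertions give different elements. In \cite{DY24,DY26} this is done by following the modified path through a system of contracting axes. We replace that global argument by a local one, in three steps.
\begin{enumerate}
\item Call a finite set $A$ \emph{$K$--expanding} if $\#(AZ)\geqslant K\cdot\#Z$ for all finite $Z$. A product of $m$ such sets has at least $K^m$ elements, whatever their relative position.
\item Inserting $h$ at the point $w.\bp$ multiplies $g$ on the left by $whw^{-1}$, at a cost in length that does not depend on $w$. Suppose that, for a fixed finite set of elements $h$, the expansion of the set of conjugates $whw^{-1}$ tends to infinity with the number of available positions $w$. We call this \emph{dispersion}. One insertion in each long block of the geodesic then gains more than it costs, which gives the growth gap (Theorem~\ref{thm:gap}).
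\item Dispersion is a property of the abstract group. We verify it using Ramsey's theorem and a ping-pong argument in the style of Powers \cite{Pow}, played on a hyperbolic space or on a vector space over a valued field.
\end{enumerate}
Part~\ref{part:one} contains the first two steps and the treatment of products. Part~\ref{part:two} contains the third step and the deduction of the theorems above.

\part{Growth Tight Actions}\label{part:one}

\section{Preliminaries}

\subsection{Growth}
Let $\X$ be a $G$--space. The function $|\cdot|$ is subadditive and its sublevel sets are finite. Growth exponents do not depend on the basepoint. If $\sigma>\rate_A$ then the Poincar\'e series $\sum_{x\in A}\exp(-\sigma|x|)$ converges.

\begin{lemma}\label{lem:count}
Let $1\in A\subset G$ and $\sigma>\rate_A$, and set $M:=\sum_{x\in A}\exp(-\sigma|x|)$. For real numbers $n,\rho\geqslant0$, at most $M^n\exp(\sigma\rho)$ elements of $G$ are products of at most $n$ elements of $A$ whose lengths add up to at most $\rho$.
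\end{lemma}
\begin{proof}
Since $M\geqslant1$ we may assume that $n$ is an integer. Pad each product with copies of $1$ so that it has exactly $n$ factors. Each of the resulting $n$--tuples contributes at least $\exp(-\sigma\rho)$ to the expansion of $M^n$.
\end{proof}

\subsection{Tame Actions}
Write $\clball{Q}{\cdot}$ for the closed $Q$--neighborhood of a point or a set. Let $\Comp_Q$ be the set of $g\in G$ for which some geodesic from $\clball{Q}{\bp}$ to $\clball{Q}{g.\bp}$ has interior disjoint from $\clball{Q}{G.\bp}$. Its growth exponent is the \emph{$Q$--complementary growth exponent}.\footnote{In \cite{ACT} this set is filtered by the length of the geodesic, which is within $2Q$ of $|g|$. We count all elements up to a given length, as in \cite{Yan19}.}

\begin{definition}\label{def:tame}
The action $G\act\X$ is \emph{tame} if, for some basepoint $\bp$ and some $Q\geqslant0$, one of the following holds.
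\begin{enumerate}
\item Any two points of $G.\bp$ are joined by some geodesic in $\clball{Q}{G.\bp}$. That is, $\X$ is \emph{quasi-convex}.
\item $\rate_{\Comp_Q}<\rate_G$.
\end{enumerate}
\end{definition}

Tameness will be used only through the next lemma, which cuts a geodesic at its returns to the orbit, as in \cite{DPPS,ACT}.

\begin{lemma}\label{lem:chain}
Suppose that $G\act\X$ is tame and $\rate_G>0$. Then $\rate_G<\infty$. Moreover, there are $c\geqslant0$ and a set $1\in E\subset G$ with $\rate_E<\rate_G$ such that each $g\in G$ admits elements $1=g_0,g_1,\dots,g_n=g$ and numbers $0=t_0\leqslant\dots\leqslant t_n=|g|$ with
\begin{equation}\label{eq:chain}
g_{i-1}^{-1}g_i\in E\quad\text{for all }i\geqslant1,\qquad |g_i^{-1}g_j|\leqslant t_j-t_i+c\quad\text{for all }i\leqslant j.
\end{equation}
\end{lemma}

We call such a sequence a \emph{chain} for $g$.

\begin{proof}
Set $c:=2Q$. In case (1) of Definition~\ref{def:tame} let $E:=\{x:|x|\leqslant c+1\}$, and in case (2) let $E$ be the union of this set with $\Comp_Q$. In both cases $\rate_E<\rate_G$.

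If $|g|=0$, take $n=1$. Otherwise, let $\gamma\colon[0,|g|]\to\X$ be a geodesic from $\bp$ to $g.\bp$, chosen inside $\clball{Q}{G.\bp}$ in case (1). The set $T:=\gamma^{-1}(\clball{Q}{G.\bp})$ is closed and contains $0$ and $|g|$. Put $t_0:=0$. Given $t_i<|g|$, let $t_{i+1}$ be the largest point of $T\cap(t_i,t_i+1]$ if this set is non-empty, and the smallest point of $T$ beyond $t_i$ if not. Then $t_{i+2}>t_i+1$, so we reach $t_n=|g|$ with $n\leqslant2|g|+1$.

Choose $g_i$ with $d(g_i.\bp,\gamma(t_i))\leqslant Q$, taking $g_0=1$ and $g_n=g$. The inequalities in \eqref{eq:chain} follow from the triangle inequality. If $t_{i+1}\leqslant t_i+1$ then $|g_i^{-1}g_{i+1}|\leqslant c+1$. If not, we are in case (2) and $g_i^{-1}g_{i+1}\in\Comp_Q$.

Finally, the chain expresses $g$ as a product of at most $2|g|+1$ elements of $E$, of total length at most $|g|+(2|g|+1)c$. Since $\rate_E$ is finite, Lemma~\ref{lem:count} gives $\rate_G<\infty$.
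\end{proof}

\section{Expansion and Dispersion}
No metric is involved in the definitions of this section.

\subsection{Expanding Sets}
\begin{definition}
The \emph{expansion} of a finite set $A\subset G$ is
\[\ex(A):=\inf\left\{\frac{\#(AZ)}{\#Z}: Z\subset G\text{ finite and non-empty}\right\}.\]
\end{definition}

Expansion is monotone in $A$, invariant under conjugation, and at most $\#A$. By induction on $m$,
\begin{equation}\label{eq:product}
\#(A_1A_2\cdots A_m)\geqslant\ex(A_1)\ex(A_2)\cdots\ex(A_m).
\end{equation}
The standard level set argument shows that expansion lifts from quotients.

\begin{lemma}\label{lem:lift}
Let $G_0\leqslant G$, let $\pi\colon G_0\to G'$ be a homomorphism, and let $A\subset G_0$ be finite. The expansion of $A$ in $G$ is at least the expansion of $\pi(A)$ in $G'$.
\end{lemma}
\begin{proof}
Left multiplication by $A$ preserves each coset $G_0x$, so it is enough to consider finite sets $Z\subset G_0$. Let $Z_j$ be the set of points of $G'$ with at least $j$ preimages in $Z$. Then $\pi(A)Z_j\subset(AZ)_j$, and hence
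\[\#(AZ)=\sum_{j\geqslant1}\#(AZ)_j\geqslant\ex(\pi(A))\sum_{j\geqslant1}\#Z_j=\ex(\pi(A))\cdot\#Z.\qedhere\]
\end{proof}

The next lemma is our source of expanding sets. It is a counting version of the use of disjoint translates in \cite{Pow}.

\begin{lemma}\label{lem:pingpong}
Let $G$ act on a non-empty set $\Omega$. For $1\leqslant i\leqslant k$ let $w_i\in G$, $U_i\subset\Omega$, and $F_i\subset G$ with $\#F_i\leqslant a$. Suppose that:
\begin{enumerate}
\item for each $i$, every point of $\Omega$ is sent into $U_i$ by some element of $F_i$, and
\item no point of $\Omega$ lies in $w_iU_i$ for more than $b$ values of $i$.
\end{enumerate}
Then $A:=\bigcup_iw_iF_iw_i^{-1}$ has $\ex(A)\geqslant k/(ab)$.
\end{lemma}
\begin{proof}
Fix $\omega\in\Omega$ and a finite set $Z\subset G$. For each pair $(i,z)$ with $z\in Z$, choose $h\in F_i$ such that $hw_i^{-1}z.\omega\in U_i$, and send $(i,z)$ to $q:=w_ihw_i^{-1}z\in AZ$. Then $q.\omega\in w_iU_i$. So, given $q$, there are at most $b$ possibilities for $i$, and then at most $a$ for $h$, and these determine $z$. Thus $k\cdot\#Z\leqslant ab\cdot\#(AZ)$.
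\end{proof}

The elements $w_i$ will be supplied by Ramsey's theorem.

\begin{lemma}\label{lem:ramsey}
Suppose that finitely many symmetric sets $S_1,\dots,S_m$ cover all but finitely many elements of $G$. For each $k$ there is an $L$ such that every $W\subset G$ with $\#W\geqslant L$ contains distinct elements $w_1,\dots,w_k$ for which all the elements $w_i^{-1}w_{i'}$, $i\neq i'$, lie in a single $S_j$.
\end{lemma}
\begin{proof}
Let $B$ be the finite symmetric set of uncovered elements. A greedy choice gives $W'\subset W$ with $\#W'\geqslant\#W/(\#B+1)$ and $w^{-1}w'\notin B$ for distinct $w,w'\in W'$. Color the pair $\{w,w'\}$ by an index $j$ with $w^{-1}w'\in S_j$, and apply Ramsey's theorem.
\end{proof}

\subsection{Dispersion}
For $F,W\subset G$ put $F^W:=\{whw^{-1}:w\in W,\ h\in F\}$.

\begin{definition}\label{def:disperse}
Let $D\leqslant G$. A family $\fam$ of subgroups of $G$ \emph{disperses modulo $D$} if there is a finite set $F\subset G$, called a \emph{witness}, with the following property. For every $K$ there is an $L$ such that
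\[\ex(H\cap F^W)\geqslant K\]
for every $H\in\fam$ and every finite $W\subset G$ that meets at least $L$ left cosets of $D$.

We apply the same term to a single subgroup, and omit `modulo $D$' when $D$ is trivial. The group $G$ is \emph{dispersive} if each of its infinite normal subgroups disperses.
\end{definition}

It is essential that $F$ does not depend on $K$. For a normal subgroup $N$ we have $N\cap F^W=(N\cap F)^W$, so the witness can be taken inside $N$.

\begin{observation}\label{obs:positive}
If some subgroup disperses modulo a subgroup of infinite index, then $\rate_G>0$ for every $G$--space. Indeed, there is then a finite set $A$ with $\ex(A)\geqslant2$, and $\#(A^m)\geqslant2^m$ by \eqref{eq:product}.
\end{observation}

\section{Growth Gap}

\begin{theorem}\label{thm:gap}
Let $G\act\X$ be a tame action, and let $D\leqslant G$ satisfy $\rate_D<\rate_G$. If a family $\fam$ of subgroups disperses modulo $D$, then there is a $\theta>0$ such that $\rate_{H\backslash G}\leqslant\rate_G-\theta$ for all $H\in\fam$.
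\end{theorem}
\begin{proof}
Write $\rate:=\rate_G$. Since $\rate>\rate_D\geqslant0$, Lemma~\ref{lem:chain} applies. It shows that $\rate$ is finite and provides $E$ and $c$. Choose $\sigma$ with $\max\{\rate_D,\rate_E\}<\sigma<\rate$, and set
\[M:=\sum_{x\in D\cup E}\exp(-\sigma|x|).\]
Let $F$ be a witness, and put $R:=c+\max_{h\in F}|h|$ and $K:=\exp(\rate R+1)$. Let $L\geqslant1$ be an integer corresponding to $K$ in Definition~\ref{def:disperse}. Define
\[\theta:=\frac{\rate-\sigma}{1+2L(\sigma c+\log M)}.\]

Fix a chain $g_0,\dots,g_n$ for each $g\in G$. Divide $\{0,\dots,n\}$ into consecutive intervals, called \emph{blocks}, by working from the left and ending a block as soon as its elements $g_i$ meet $L$ left cosets of $D$. The blocks that end in this way are \emph{complete}. There may be one further, incomplete, block. Let $m(g)$ be the number of complete blocks.

\begin{claim}\label{claim:few}
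There is a constant $C$ such that, for all $r>0$, at most $C\exp((\rate-\theta)r)$ elements $g$ satisfy $|g|\leqslant r$ and $m(g)<\theta r$.
\end{claim}

Move through the chain of $g$ as follows, starting at the index $0$. From an index $i$, jump to the last index $i'$ of the same block with $g_{i'}D=g_iD$. Then, unless $i'=n$, step to $i'+1$ and repeat. A jump contributes a factor $g_i^{-1}g_{i'}\in D$, and a step contributes a factor in $E$.

Different jumps in one block occur in different cosets of $D$, so each block accounts for at most $L$ jumps and $L$ steps. Thus $g$ is a product of at most $\nu:=2L(\theta r+1)$ elements of $D\cup E$. By \eqref{eq:chain} their total length is at most $r+\nu c$. By Lemma~\ref{lem:count} the number of such $g$ is at most
\[\exp\bigl(\sigma r+2L(\theta r+1)(\sigma c+\log M)\bigr).\]
The coefficient of $r$ in the exponent is $\rate-\theta$, which proves the claim.

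\begin{claim}\label{claim:many}
Let $H\in\fam$. If $|g|\leqslant r$ and $m(g)\geqslant m:=\lceil\theta r\rceil$, then $Hg$ contains at least $K^m$ elements of length at most $r+c+mR$.
\end{claim}

For $1\leqslant s\leqslant m$ let $W_s$ be the set of $g_i$ with $i$ in the $s$--th complete block, and put $A_s:=H\cap F^{W_s}$. Then $\ex(A_s)\geqslant K$. By \eqref{eq:product} the subset $A_1\cdots A_mg$ of $Hg$ has at least $K^m$ elements. Each of them has the form
\[(g_{i_1}h_1g_{i_1}^{-1})\cdots(g_{i_m}h_mg_{i_m}^{-1})\,g
=g_{i_1}\,h_1\,(g_{i_1}^{-1}g_{i_2})\,h_2\cdots h_m\,(g_{i_m}^{-1}g)\]
with $i_1<\dots<i_m$ and $h_s\in F$. By \eqref{eq:chain}, its length is at most $|g|+(m+1)c+\sum_s|h_s|\leqslant r+c+mR$. This proves the claim.

Every coset counted by $\{Hg:|g|\leqslant r\}$ has a representative to which one of the two claims applies. Distinct cosets are disjoint, so
\[\#\{Hg:|g|\leqslant r\}\leqslant C\exp((\rate-\theta)r)+K^{-m}\,\#\{x\in G:|x|\leqslant r+c+mR\},\]
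where $m=\lceil\theta r\rceil$. The exponential growth rate of the second term is at most
\[\rate(1+\theta R)-\theta(\rate R+1)=\rate-\theta.\qedhere\]
\end{proof}

Taking $D$ trivial and using Observation~\ref{obs:positive}, we obtain:

\begin{corollary}\label{cor:dispersive}
Every tame action of a dispersive group is growth tight.
\end{corollary}

\section{Subdirect Products}

\begin{definition}
A group $G$ is \emph{semi-dispersive} if there are a finite index subgroup $G_0$ and finitely many surjections $\pi_i\colon G_0\to\Lambda_i$ onto dispersive groups such that $\bigcap_i\ker\pi_i$ is finite.
\end{definition}

Dispersive groups are semi-dispersive, and a finite direct product of semi-dispersive groups is semi-dispersive.

\begin{proposition}\label{prop:perp}
Let $N$ be a normal subgroup of a semi-dispersive group $G$. There is a normal subgroup $N^\perp$ of $G$ such that $N\cap N^\perp$ is finite and $N$ disperses modulo $N^\perp$.
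\end{proposition}
\begin{proof}
Let $G_1$ be the normal core of $G_0$ in $G$, and put $N_1:=N\cap G_1$. Let $I$ be the set of $i$ such that $\pi_i(N_1)$ is infinite, and define
\[D:=\{g\in G_1:\pi_i(g)=1\text{ for all }i\in I\}.\]
Then $D$ is normal in $G_0$. Every $\pi_i$ has finite image on $D\cap N=D\cap N_1$, so $D\cap N$ is finite.

We first show that $N$ disperses modulo $D$. For $i\in I$ the group $\pi_i(N_1)$ is an infinite normal subgroup of $\Lambda_i$. Choose a finite set $F_i\subset N_1$ whose image is a witness for it, and let $F:=\bigcup_{i\in I}F_i$. Given $K$, let $L_0$ be a value of $L$ that works for all $i\in I$.

Suppose that $W$ meets more than $[G:G_1]\,L_0^{\#I}$ cosets of $D$. There are $g\in G$ and $W'\subset G_1$ such that $gW'\subset W$ and $W'$ meets more than $L_0^{\#I}$ cosets of $D$. Since $G_1/D$ embeds in $\prod_{i\in I}\Lambda_i$, some $i\in I$ has $\#\pi_i(W')\geqslant L_0$. We have $F^W\subset N$, and conjugation invariance and Lemma~\ref{lem:lift} give
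\[\ex(F^W)\geqslant\ex(F^{W'})\geqslant\ex\bigl(\pi_i(F_i)^{\pi_i(W')}\bigr)\geqslant K.\]

It remains to replace $D$ by a normal subgroup of $G$. Let $D'$ be a conjugate of $D$. It is normal in $G_1$, and $D'\cap N$ is finite. For $w\in D'$ and $h\in F\subset N_1$ the commutator $whw^{-1}h^{-1}$ lies in $D'\cap N$. So for all finite $W\subset D'$ the set $F^W$ lies in the fixed finite set $(D'\cap N)F$, and its expansion is bounded. By the previous paragraph, $D'$ meets only finitely many cosets of $D$.

Thus $g^{-1}Dg\cap D$ has finite index in $g^{-1}Dg$ for every $g\in G$. Equivalently, $D\cap gDg^{-1}$ has finite index in $D$. There are finitely many conjugates of $D$, so their intersection $N^\perp$ has finite index in $D$. A set that meets $L\cdot[D:N^\perp]$ cosets of $N^\perp$ meets at least $L$ cosets of $D$. Hence $N$ disperses modulo $N^\perp$.
\end{proof}

\begin{theorem}\label{thm:semi}
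Let $G\act\X$ be a tame action of a semi-dispersive group. A normal subgroup $N$ satisfies $\rate_{G/N}=\rate_G$ if and only if $\rate_{N^\perp}=\rate_G$. The action fails to be growth tight if and only if there are infinite normal subgroups $N$ and $N'$ with $N\cap N'$ finite and $\rate_{N'}=\rate_G$.
\end{theorem}
\begin{proof}
If $N'$ is any subgroup with $N\cap N'$ finite, then the map $N'\to G/N$ has fibers of bounded size, so $\rate_{N'}\leqslant\rate_{G/N}\leqslant\rate_G$. This proves both `if' statements.

If $\rate_{N^\perp}<\rate_G$ then $\rate_{G/N}<\rate_G$, by Proposition~\ref{prop:perp} and Theorem~\ref{thm:gap}. Finally, suppose that $N$ is infinite and $\rate_{G/N}=\rate_G$. Then $\rate_{N^\perp}=\rate_G$. Also $N^\perp$ has infinite index, so $\rate_G>0$ by Observation~\ref{obs:positive}. Hence $N':=N^\perp$ is infinite.
\end{proof}

\begin{corollary}\label{cor:product}
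Let $G=\Lambda_1\times\dots\times\Lambda_n$ be a product of infinite dispersive groups. A tame action of $G$ is growth tight if and only if each of the $n$ subgroups $\prod_{j\neq i}\Lambda_j$ has growth exponent less than $\rate_G$.
\end{corollary}
\begin{proof}
If $\prod_{j\neq i}\Lambda_j$ has exponent $\rate_G$, then so does $G/\Lambda_i$. Conversely, let $N$ be an infinite normal subgroup. Run the proof of Proposition~\ref{prop:perp} with $G_0=G$ and the coordinate projections. The set $I$ is non-empty and $N^\perp=\prod_{j\notin I}\Lambda_j$, so Theorem~\ref{thm:semi} applies.
\end{proof}

\part{Examples of Dispersive Groups}\label{part:two}

For a finite set $P\subset G$, let $\fam_P$ be the family of subgroups \emph{confined by $P$}. These are the subgroups $H$ such that $H\cap gPg^{-1}\neq\emptyset$ for every $g\in G$. A normal subgroup is confined by $\{p\}$ for each of its elements $p$.

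\section{Acylindrically Hyperbolic Groups}

An isometric action on a space $\Y$ is \emph{acylindrical} if for each $\epsilon$ there are $R$ and $n$ such that, whenever two points are at distance at least $R$, at most $n$ group elements move both of them by at most $\epsilon$. A group is \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a geodesic hyperbolic space. We use the following known facts about such a group $G$.
\begin{itemize}
\item There is a largest finite normal subgroup $\Fin(G)$ \cite[Theorem~6.14]{DGO}. The quotient $\bar G:=G/\Fin(G)$ is acylindrically hyperbolic and has no non-trivial finite normal subgroup \cite[Lemma~5.10]{Hul}.
\item The group $\bar G$ has a non-elementary acylindrical action on a geodesic hyperbolic space $\Y$, with a loxodromic element $a$ such that $\langle a\rangle$ is the maximal virtually cyclic subgroup containing $a$ \cite[Theorem~1.2]{Osi}, \cite[Lemma~5.6]{Hul}. In particular $\langle a\rangle$ is malnormal \cite[Corollary~6.6]{DGO} and has infinite index.
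\item A subgroup of $\bar G$ that contains a loxodromic element is virtually cyclic or contains two loxodromic elements with disjoint fixed point sets \cite[Theorem~1.1]{Osi}. So $\langle a\rangle$ is the full stabilizer of its attracting point $a^+\in\partial\Y$, and also of its repelling point $a^-$.
\end{itemize}
We also use north--south dynamics on the metrizable space $\Y\cup\partial\Y$: given neighborhoods $U$ of $a^+$ and $V$ of $a^-$, all large powers of $a$ map the complement of $V$ into $U$ \cite[Section~6.1]{DSU}.

\begin{lemma}\label{lem:three}
Let $G$ act acylindrically on a geodesic hyperbolic space $\Y$. Let $a_1,a_2,a_3$ be loxodromic elements with distinct attracting points $\xi_1,\xi_2,\xi_3$. There are sets $U_j\subset\Y$, each the intersection of $\Y$ with a neighborhood of $\xi_j$, such that all but finitely many $y\in G$ satisfy $yU_j\cap U_j=\emptyset$ for at least one $j$.
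\end{lemma}
\begin{proof}
Fix $b\in\Y$ and write $(\cdot\mid\cdot)$ for the Gromov product based at $b$. Choose $\Delta$ so that $(x\mid z)\geqslant\min\{(x\mid x'),(x'\mid z)\}-\Delta$ for all $x,x',z\in\Y$.

If the lemma fails, there are pairwise distinct $y_n\in G$ and points $x_{j,n}\in\Y$ such that both $x_{j,n}$ and $x'_{j,n}:=y_n.x_{j,n}$ converge to $\xi_j$, for each $j$. As the $\xi_j$ are distinct, there is a $\kappa$ that bounds $(x_{j,n}\mid x_{j',n})$ and $(x'_{j,n}\mid x'_{j',n})$ for all $j\neq j'$ and all large $n$.

At most one $j$ has $(y_n^{-1}.b\mid x_{j,n})>\kappa+\Delta$, and at most one has $(y_n.b\mid x'_{j,n})>\kappa+\Delta$. Using an index $j$ with neither property, we get
\[d(b,y_n.b)=(y_n^{-1}.b\mid x_{j,n})+(y_n.b\mid x'_{j,n})\leqslant2\kappa+2\Delta=:\epsilon_0.\]

The orbit $m\mapsto a_1^m.b$ is a quasi-geodesic. Hence there is an $\epsilon_1$ such that, for each $m\geqslant0$, the point $z:=a_1^m.b$ satisfies $(z\mid x)\geqslant d(b,z)-\epsilon_1$ for all $x\in\Y$ sufficiently close to $\xi_1$. Fix $m$. For large $n$ this inequality holds for both $x_{1,n}$ and $x'_{1,n}$. Moving the basepoint from $y_n.b$ to $b$ changes Gromov products by at most $\epsilon_0$, so
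\[(y_n.z\mid x'_{1,n})\geqslant(z\mid x_{1,n})-\epsilon_0\geqslant d(b,z)-\epsilon_0-\epsilon_1.\]
Therefore $(z\mid y_n.z)\geqslant d(b,z)-\epsilon_0-\epsilon_1-\Delta$. Since $d(b,y_n.z)\leqslant d(b,z)+\epsilon_0$, it follows that
\[d(z,y_n.z)\leqslant3\epsilon_0+2\epsilon_1+2\Delta=:\epsilon.\]
So infinitely many elements move both $b$ and $z$ by at most $\epsilon$. As $\epsilon$ does not depend on $m$, this contradicts acylindricity.
\end{proof}

The elements $fpf^{-1}$ in the next proof are the ones used for confined subgroups in \cite{CGYZ,DY24}.

\begin{proposition}\label{prop:acyl}
Let $G$ be acylindrically hyperbolic and let $P\subset G\setminus\Fin(G)$ be finite. Then $\fam_P$ disperses. In particular, $G$ is dispersive.
\end{proposition}
\begin{proof}
Take $\Y$ and $a$ as above, and let $G$ act on $\Y$ through $\bar G$. This action is still acylindrical. By malnormality, each $p\in P$ fixes at most one point of the infinite orbit $\bar G.a^-$. Choose three points of this orbit that are not fixed by any element of $P$. The corresponding conjugates of $a$ lift to loxodromic elements $a_1,a_2,a_3\in G$. Their attracting points are distinct, since $a^+$ and $a^-$ have the same stabilizer. Let $U_1,U_2,U_3$ be given by Lemma~\ref{lem:three}.

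Choose a neighborhood $V_j$ of the repelling point of $a_j$ with $pV_j\cap V_j=\emptyset$ for all $p\in P$. Let $f_j$ be a power of $a_j$ with $f_j(\Y\setminus V_j)\subset U_j$. If $x\in\Y\setminus U_j$ then $f_j^{-1}.x\in V_j$, so $pf_j^{-1}.x\notin V_j$. Hence
\begin{equation}\label{eq:push}
f_jpf_j^{-1}(\Y\setminus U_j)\subset U_j\quad\text{for all }p\in P.
\end{equation}
We claim that $F:=\{1\}\cup\{f_jpf_j^{-1}:p\in P,\ 1\leqslant j\leqslant3\}$ is a witness.

Given $k$, apply Lemma~\ref{lem:ramsey} to the symmetric sets $S_j:=\{y:yU_j\cap U_j=\emptyset\}$ to obtain $L$. If $\#W\geqslant L$, there are $j$ and $w_1,\dots,w_k\in W$ such that the sets $w_iU_j$ are pairwise disjoint. Let $H\in\fam_P$. For each $i$ choose $p_i\in P$ with $(w_if_j)p_i(w_if_j)^{-1}\in H$, and put $F_i:=\{1,f_jp_if_j^{-1}\}$. Then $w_iF_iw_i^{-1}\subset H\cap F^W$. By \eqref{eq:push}, every point of $\Y$ is sent into $U_j$ by an element of $F_i$. Lemma~\ref{lem:pingpong} gives $\ex(H\cap F^W)\geqslant k/2$.

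Finally, an infinite normal subgroup contains some $p\notin\Fin(G)$, and so belongs to $\fam_{\{p\}}$.
\end{proof}

\section{Linear Groups}

As in Tits' proof of his alternative \cite{Tit}, we look for an absolute value in which the relevant matrices are large. We cannot choose these matrices, since they are dictated by a geodesic, so we must allow valued fields that are not locally compact. Lemma~\ref{lem:flat} serves as a substitute for compactness. No proximal elements are needed.

Given an absolute value on a field, the norm $\|\cdot\|$ of a vector, a linear functional, or a matrix is the largest absolute value of its entries.

\subsection{Absolute Values}
The following lemma is a form of a result of Guentner, Higson, and Weinberger \cite{GHW}; see also \cite{GTY}. We include a proof.

\begin{lemma}\label{lem:places}
Let $A$ be a finitely generated integral domain with fraction field $\kk_0$. Suppose that a number $T_v>0$ is given for every absolute value $v$ on $\kk_0$. There is a finite set $\places$ of absolute values such that
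\[\{x\in A:|x|_v\leqslant T_v\text{ for all }v\in\places\}\]
is finite.
\end{lemma}
\begin{proof}
In characteristic zero we may enlarge $A$ by inverting an integer. By Noether normalization we may then assume that $A$ is finite over a polynomial ring $A_1=A_0[t_1,\dots,t_m]$, where $A_0$ is $\mathbb{F}_p$ or $\mathbb{Z}[1/q]$. Let $\kk_1$ be the fraction field of $A_1$. Since $A_1$ is integrally closed, the minimal polynomial over $\kk_1$ of any $x\in A$ has coefficients in $A_1$. Its degree is at most $[\kk_0:\kk_1]$.

An absolute value $u$ on $\kk_1$ has finitely many extensions $v$ to $\kk_0$. They are induced by the $\kk_1$--embeddings of $\kk_0$ in an algebraic closure of the completion of $\kk_1$. If $|x|_v\leqslant T_v$ for all of them, then all roots of the minimal polynomial of $x$ are bounded. Its coefficients are therefore bounded, with respect to $u$, by a number $T'_u$ that does not depend on $x$. So it suffices to prove the lemma for $A_1$.

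The absolute value $\exp(\deg)$, where $\deg$ is total degree, restricts us to polynomials of degree at most some $n$. This finishes the proof if $A_0=\mathbb{F}_p$. If $A_0=\mathbb{Z}[1/q]$, add the Gauss absolute values for the primes dividing $q$. These bound the denominators of the coefficients, and so restrict us to a lattice in the space of real polynomials of degree at most $n$.

Points of $\mathbb{R}^m$ with algebraically independent coordinates are dense. We can therefore choose finitely many of them such that evaluation at these points is injective on this space. Each such point $\tau$ defines an absolute value $x\mapsto|x(\tau)|$ on $\kk_1$. Adding these restricts us to a bounded, hence finite, subset of the lattice.
\end{proof}

\subsection{Functionals in Ramsey Position}

\begin{lemma}\label{lem:flat}
For $d\geqslant1$ and $\lambda\in(0,1]$ there is an $\eta\in(0,\lambda)$ such that for every $k$ there is an $\ell$ with the following property. Let $\kk_0$ be a field with an absolute value, and let $\varphi_{ij}$, for distinct $i,j\in\{1,\dots,\ell\}$, be linear functionals of norm $1$ on $\kk_0^d$. Then there is a set $I\subset\{1,\dots,\ell\}$ of size $k$ such that the following holds for every $i\in I$, for each of the two sets $J=\{j\in I:j<i\}$ and $J=\{j\in I:j>i\}$, and for every non-zero $\xi\in\kk_0^d$:
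\begin{quote}
if $|\varphi_{ij}(\xi)|\leqslant\eta\|\xi\|$ for at least $d$ indices $j\in J$, then $|\varphi_{ij}(\xi)|<\lambda\|\xi\|$ for all $j\in J$.
\end{quote}
\end{lemma}
\begin{proof}
Put $\epsilon_r:=(\lambda/3d)^{r-1}$ and $\eta:=\lambda\epsilon_d/(3d\cdot d!)$. For a family of $r$ functionals, let $\vol$ be the largest absolute value of an $r\times r$ minor of the matrix having them as rows, with $\vol=0$ if $r>d$. Call the family \emph{thick} if $\vol\geqslant\epsilon_r$. A single functional of norm $1$ is thick, and a family of $d+1$ functionals is not.

For $1\leqslant r\leqslant d+1$, color each set $S$ of $r+1$ indices by recording whether $(\varphi_{ij})_{j\in S\setminus\{i\}}$ is thick for $i=\min S$, and whether it is thick for $i=\max S$. By Ramsey's theorem, if $\ell$ is large in terms of $k$ and $d$, there is a set $I$ of size $k$ that is homogeneous for all these colorings.

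Fix $i$, $J$, and $\xi$ satisfying the hypothesis, and rescale so that $\|\xi\|=1$. If $\#J\leqslant d$ there is nothing to prove, since $\eta<\lambda$. Otherwise, by homogeneity, there is an $r$ with $1\leqslant r\leqslant d$ such that all subfamilies of $(\varphi_{ij})_{j\in J}$ of size $r$ are thick and none of size $r+1$ is.

Choose distinct $j_1,\dots,j_r\in J$ with $|\varphi_{ij_s}(\xi)|\leqslant\eta$, and let $j$ be any other element of $J$. Choose $r$ columns on which $\varphi_{ij_1},\dots,\varphi_{ij_r}$ have a minor of absolute value at least $\epsilon_r$. Form the square matrix with rows indexed by $j_1,\dots,j_r,j$ that consists of these $r$ columns and a last column listing the values of the functionals at $\xi$.

By linearity in the last column, its determinant has absolute value at most $d\epsilon_{r+1}$. Expanding along the last column, and bounding the other $r$ cofactors by $r!$, we find
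\[\epsilon_r|\varphi_{ij}(\xi)|\leqslant d\epsilon_{r+1}+r\cdot r!\,\eta.\]
Hence $|\varphi_{ij}(\xi)|\leqslant\lambda/3+\lambda/3<\lambda$.
\end{proof}

\subsection{Transverse Sets}
In this subsection $\kk$ is an algebraically closed field, and $G$ is a finitely generated group with a representation $G\to\SL_d(\kk)$ that has finite kernel. We omit the representation from the notation. The matrix entries of $G$ generate a finitely generated domain $A$, with fraction field $\kk_0$.

\begin{definition}
A set $F\subset G$ is \emph{transverse} if, for every non-zero $\xi\in\kk^d$ and all non-zero linear functionals $\varphi,\psi$ on $\kk^d$, some $h\in F$ has $\varphi(h\xi)\psi(h\xi)\neq0$.
\end{definition}

Finite sets of this kind are familiar from the work of Abels, Margulis, and Soifer \cite{AMS}.

\begin{lemma}\label{lem:transverse}
Every transverse set contains a finite transverse set. If $F$ is finite and transverse, then for every absolute value on $\kk_0$ there is a $\lambda\in(0,1]$ with the following property. For every non-zero $\xi\in\kk_0^d$ and all functionals $\varphi,\psi$ of norm $1$ on $\kk_0^d$, some $h\in F$ satisfies
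\[\min\{|\varphi(h\xi)|,|\psi(h\xi)|\}\geqslant\lambda\|h\xi\|.\]
\end{lemma}
\begin{proof}
Regard $q_h:=\varphi(h\xi)\psi(h\xi)$ as a polynomial over $\kk_0$ in the $3d$ coordinates of $\xi$, $\varphi$, and $\psi$. Transversality says that at each common zero of the $q_h$ in $\kk^{3d}$, one of $\xi,\varphi,\psi$ vanishes. So the first statement follows from Hilbert's basis theorem.

Now let $F$ be finite. By the Nullstellensatz, each monomial $\xi_\alpha\varphi_\beta\psi_\gamma$ has a power of the form $\sum_{h\in F}r_hq_h$. The polynomials $r_h$ can be taken over $\kk_0$, since their coefficients solve a linear system over $\kk_0$. Rescale $\xi$ so that $\|\xi\|=1$, and evaluate this identity for indices with $|\xi_\alpha|=|\varphi_\beta|=|\psi_\gamma|=1$. We find $\max_h|q_h|\geqslant1/C$, where $C$ depends only on $F$ and the absolute value. The quantities $\|h\xi\|$, $|\varphi(h\xi)|$, and $|\psi(h\xi)|$ are bounded above in terms of the same data, and the second statement follows.
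\end{proof}

\begin{proposition}\label{prop:linearkey}
Let $T_1,\dots,T_m$ be finite transverse subsets of $G$. Let $\fam$ be a family of subgroups such that every conjugate of every member of $\fam$ contains one of these sets. Then $\fam$ disperses, with witness $F:=T_1\cup\dots\cup T_m$.
\end{proposition}
\begin{proof}
For each absolute value $v$ on $\kk_0$, choose $\lambda_v$ so that Lemma~\ref{lem:transverse} holds for all of $T_1,\dots,T_m$. Let $\eta_v$ be the corresponding constant of Lemma~\ref{lem:flat}. Consider the symmetric sets
\[S_v:=\{y\in G:\|y\|_v\|y^{-1}\|_v>\eta_v^{-2}\}.\]
A matrix of determinant $1$ has norm at least $1/d$, so $y\notin S_v$ implies $\|y\|_v\leqslant d\eta_v^{-2}$. By Lemma~\ref{lem:places}, and since the kernel of the representation is finite, there is a finite set $\places$ such that the sets $S_v$ with $v\in\places$ cover all but finitely many elements of $G$.

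Fix $k$. Let $\ell$ be large enough for Lemma~\ref{lem:flat} with each $\lambda_v$, $v\in\places$. By Lemma~\ref{lem:ramsey} there is an $L$ such that every $W$ with $\#W\geqslant L$ contains $w_1,\dots,w_\ell$ for which all the elements
\[y_{ij}:=w_j^{-1}w_i,\qquad i\neq j,\]
lie in a single $S_v$ with $v\in\places$. We fix this $v$ and drop it from the notation.

Let $\varphi_{ij}$ be a row of $y_{ij}$ containing an entry of largest absolute value, divided by that entry. Then $\|\varphi_{ij}\|=1$, and
\begin{equation}\label{eq:row}
\|y_{ij}\xi\|\geqslant\|y_{ij}\|\cdot|\varphi_{ij}(\xi)|\quad\text{for all }\xi\in\kk_0^d.
\end{equation}
Let $I$ be the set of size $k$ given by Lemma~\ref{lem:flat}, and put $\Omega:=\kk_0^d\setminus\{0\}$. Say that $\xi\in\Omega$ is \emph{small for $(i,j)$} if $|\varphi_{ij}(\xi)|\leqslant\eta\|\xi\|$. For $i\in I$ define
\[U_i:=\{\xi\in\Omega:\xi\text{ is small for }(i,j)\text{ for at most }2d-2\text{ indices }j\in I\setminus\{i\}\}.\]
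Let $H\in\fam$. For each $i\in I$ let $F_i$ be one of $T_1,\dots,T_m$ that is contained in $w_i^{-1}Hw_i$. We check the two hypotheses of Lemma~\ref{lem:pingpong}.

First, fix $i\in I$ and $\xi\in\Omega$. Let $\varphi$ be one of the $\varphi_{ij}$ with $j\in I$ and $j<i$, and let $\psi$ be one with $j\in I$ and $j>i$. If either range is empty, use any functional of norm $1$ instead. By Lemma~\ref{lem:transverse} some $h\in F_i$ has $|\varphi(h\xi)|\geqslant\lambda\|h\xi\|$ and $|\psi(h\xi)|\geqslant\lambda\|h\xi\|$. By the choice of $I$, the vector $h\xi$ is small for $(i,j)$ for at most $d-1$ indices $j\in I$ on each side of $i$. Thus $h\xi\in U_i$.

Second, suppose that $\omega\in w_iU_i$ for all $i$ in a set $I'\subset I$ of size $n\geqslant1$. Put $\xi_i:=w_i^{-1}\omega$, so that $\xi_j=y_{ij}\xi_i$. For distinct $i,j\in I'$, either $\xi_i$ is small for $(i,j)$ or $\xi_j$ is small for $(j,i)$. Otherwise two applications of \eqref{eq:row} would give
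\[\|\xi_j\|>\eta\|y_{ij}\|\,\|\xi_i\|>\eta^2\|y_{ij}\|\,\|y_{ji}\|\,\|\xi_j\|>\|\xi_j\|.\]
Counting pairs, and using $\xi_i\in U_i$, we get $\binom n2\leqslant(2d-2)n$. So $n<4d$.

Since $w_iF_iw_i^{-1}\subset H\cap F^W$, Lemma~\ref{lem:pingpong} gives
\[\ex(H\cap F^W)\geqslant\frac{k}{4d\cdot\#F}.\]
Here $k$ is arbitrary, and $L$ does not depend on $H$.
\end{proof}

\subsection{Zariski Dense Subgroups}
We identify an algebraic group over $\kk$ with its group of $\kk$--points. A connected almost simple group $\bS$ is perfect and has finite center, and each of its proper abstract normal subgroups is central. See \cite{Hum} for these facts and for the structure theory used below.

\begin{proposition}\label{prop:simple}
Let $G$ be a finitely generated, Zariski dense subgroup of a connected almost simple algebraic group $\bS$. If $P\subset G$ is a finite set of non-central elements, then $\fam_P$ disperses. In particular, $G$ is dispersive.
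\end{proposition}
\begin{proof}
Choose a non-trivial irreducible rational representation of $\bS$. Its kernel is finite and its image lies in some $\SL_d(\kk)$, so the previous subsection applies to $G$.

Let $H\in\fam_P$, with Zariski closure $\mathbf{H}$. The finitely many closed sets $\{s\in\bS:sps^{-1}\in\mathbf{H}\}$, for $p\in P$, cover $G$, and therefore cover $\bS$. As $\bS$ is an irreducible variety, one of them equals $\bS$. So $\mathbf{H}$ contains a non-central conjugacy class, and $\mathbf{H}=\bS$.

For non-zero $\xi,\varphi,\psi$, the regular functions $s\mapsto\varphi(s\xi)$ and $s\mapsto\psi(s\xi)$ on $\bS$ are non-zero, because the representation is irreducible. Their product is non-zero, and so does not vanish identically on $H$. Thus $H$ is transverse, and it contains a finite transverse set by Lemma~\ref{lem:transverse}.

The family $\fam_P$ is a closed subset of the compact space $\{0,1\}^G$, and containing a given finite set is an open condition. So there are finite transverse sets $T_1,\dots,T_m$ such that each member of $\fam_P$ contains one of them. Since $\fam_P$ is invariant under conjugation, Proposition~\ref{prop:linearkey} applies.

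Finally, an infinite normal subgroup of $G$ contains a non-central element $p$, and so belongs to $\fam_{\{p\}}$.
\end{proof}

\begin{proposition}\label{prop:semisimple}
A finitely generated linear group with no infinite solvable normal subgroup is semi-dispersive.
\end{proposition}
\begin{proof}
Let $G\leqslant\GL_n(\kk)$, with $\kk$ algebraically closed. Let $\bG^\circ$ be the identity component of the Zariski closure of $G$. The subgroup $G_0:=G\cap\bG^\circ$ has finite index in $G$, so it is finitely generated, and it is Zariski dense in $\bG^\circ$.

Dividing $\bG^\circ$ by its radical and passing to the adjoint group gives a surjection $\bG^\circ\to\bS_1\times\dots\times\bS_m$ onto a product of connected simple groups. Its kernel is the largest solvable normal subgroup of $\bG^\circ$, and hence is normalized by $G$. The intersection of the kernel with $G$ is thus a solvable normal subgroup of $G$, and is finite. The image of $G_0$ in each $\bS_i$ is finitely generated and Zariski dense, so it is dispersive by Proposition~\ref{prop:simple}.
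\end{proof}

\section{Growth Tight Examples}
We now assemble the results stated in the introduction.

\begin{theorem}\label{thm:main}
Let $G$ be a finitely generated group that is acylindrically hyperbolic, or is Zariski dense in a connected almost simple algebraic group over an algebraically closed field. Every tame action $G\act\X$ is growth tight.

Moreover, let $P\subset G$ be a finite set that is disjoint from every finite normal subgroup. Then there is a $\theta>0$ such that $\rate_{H\backslash G}\leqslant\rate_G-\theta$ for every subgroup $H$ confined by $P$.
\end{theorem}
\begin{proof}
By Propositions~\ref{prop:acyl} and~\ref{prop:simple}, the infinite group $G$ is dispersive and $\fam_P$ disperses. Observation~\ref{obs:positive} gives $\rate_G>0$. Apply Corollary~\ref{cor:dispersive}, and Theorem~\ref{thm:gap} with $D$ trivial.
\end{proof}

\begin{theorem}\label{thm:characterization}
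Let $G$ be a finite direct product of finitely generated groups, each of which is acylindrically hyperbolic or is linear with no infinite solvable normal subgroup. Each normal subgroup $N$ has an associated normal subgroup $N^\perp$, with $N\cap N^\perp$ finite, such that for every tame action of $G$ we have $\rate_{G/N}=\rate_G$ if and only if $\rate_{N^\perp}=\rate_G$.

A tame action of $G$ fails to be growth tight if and only if $G$ has two infinite normal subgroups with finite intersection, one of which has growth exponent $\rate_G$.
\end{theorem}
\begin{proof}
The factors are semi-dispersive by Propositions~\ref{prop:acyl} and~\ref{prop:semisimple}, so $G$ is semi-dispersive. Apply Proposition~\ref{prop:perp} and Theorem~\ref{thm:semi}.
\end{proof}

For products of the groups in Theorem~\ref{thm:main}, the criterion takes the explicit form of Corollary~\ref{cor:product}. This gives the statement about $F_2\times F_2$ in the introduction.

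Theorem~\ref{thm:main} applies to every finitely generated subgroup of $\SL_2(\kk)$ that is not virtually solvable, since such a subgroup is Zariski dense. For examples of higher rank, let $\EL_n(A)$ denote the group generated by the elementary matrices over a ring $A$.

\begin{corollary}\label{cor:elementary}
Let $A$ be an infinite, finitely generated integral domain, and let $n\geqslant3$. Every tame action of $\EL_n(A)$ is growth tight, although this group is not acylindrically hyperbolic. If $A$ has a non-zero ideal with infinite quotient, then $\EL_n(A)$ has an infinite normal subgroup of infinite index. All of this applies to $\SL_n(\mathbb{Z}[t])$.
\end{corollary}
\begin{proof}
The commutator relations between elementary matrices show that $\EL_n(A)$ is finitely generated. As $A$ is infinite, the Zariski closure of $\EL_n(A)$ contains every root subgroup of $\SL_n$, so it equals $\SL_n$. Hence Theorem~\ref{thm:main} applies.

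Mimura \cite{Mim} proved that every homomorphism from $\EL_n(A)$ to an acylindrically hyperbolic group has image that is elliptic in all acylindrical actions on hyperbolic spaces. So $\EL_n(A)$ is not acylindrically hyperbolic.

If $\mathfrak{a}$ is a non-zero ideal with $A/\mathfrak{a}$ infinite, then $\EL_n(A)\to\EL_n(A/\mathfrak{a})$ has infinite kernel and infinite image. Finally, $\SL_n(\mathbb{Z}[t])=\EL_n(\mathbb{Z}[t])$ by a theorem of Suslin \cite{Sus}, and we can take $\mathfrak{a}=(t)$.
\end{proof}

In particular, these groups have no strongly contracting element in any $G$--space.

A finite subset of an amenable subgroup has expansion at most $1$, so an amenable subgroup cannot disperse modulo a subgroup of infinite index. A different idea is therefore needed for linear groups with an infinite solvable normal subgroup.

\begin{question}\label{q:radical}
Which finitely generated linear groups with infinite solvable radical are growth tight for every word metric? Is $\mathbb{Z}^3\rtimes\SL_3(\mathbb{Z})$ one of them?
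\end{question}

\end{document}
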